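\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}

\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\e}{\epsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\ba}{\mathbf a}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\numberwithin{equation}{section}

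\begin{document}

\title{\bf\Large Homogenization of Non-symmetric Jump Processes\\ in Periodic and Random Media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace{-0.5in}

\begin{abstract}
We consider non-symmetric jump processes of index $\alpha\in(0,2)$ on $\R^d$ whose drift and jump intensity are local functions of an i.i.d.\ random field. For $d>2\alpha$ we show that, in almost every medium, the rescaled process is asymptotically a L\'evy process with deterministic characteristics. No reversibility, balance, incompressibility or weakness of the disorder is assumed. Periodic media are covered in every dimension. The error is of order $\e^{\min\{\alpha,2-\alpha\}}$ up to an arbitrarily small power of $\e$, and this exponent is optimal. The main step is to construct a stationary solution of the cell problem with moments of all orders, for which the condition $d>2\alpha$ is sharp.
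\end{abstract}

\section{Introduction}

A jump process of L\'evy type is described by a drift and a jump kernel, both depending on the current position. We call it non-symmetric when no symmetry is imposed on its generator. Such a process has in general no Dirichlet form and no explicit invariant measure.

Homogenization asks whether a process in a finely structured medium behaves on large scales like one with constant coefficients. In a periodic medium the process projects to a torus, and compactness provides the invariant measure against which the coefficients are averaged. Media with random defects allow no such reduction. For a non-symmetric process it is then unclear even whether time averages of the coefficients converge.

Let $B$ be the open unit ball and $\nu(dz)=|z|^{-d-\alpha}dz$. Huang, Duan and Song \cite[Theorem 3.2]{HDS} proved convergence to a L\'evy process for the processes generated by
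\begin{equation}\label{Ae}
\begin{split}
\mathcal A^\e g(x)={}&\int\big[g(x+z)-g(x)-\ind_{\{\alpha\ge1\}}\ind_B(z)\,z\cdot\nabla g(x)\big]\kappa(x/\e,z,z/\e)\,\nu(dz)\\
&+\ind_{\{\alpha>1\}}\big(\e^{1-\alpha}b(x/\e)+c(x/\e)\big)\cdot\nabla g(x).
\end{split}
\end{equation}
(We absorb the angular part of their stable density into $\kappa$.) Their coefficients are periodic and H\"older continuous in $x$, their drift $b$ is centered, and no rate is given. We work with the general microscopic operator
\begin{equation}\label{L}
\cL^\omega g(x)=b(\omega,x)\cdot\nabla g(x)+\int\big[g(x+z)-g(x)-\ind_B(z)\,z\cdot\nabla g(x)\big]k(\omega,x,z)\,\nu(dz),
\end{equation}
where $\omega$ denotes the medium. The coefficients may also depend on $\e$, so that \eqref{Ae} is included after rescaling. Our main result, Theorem \ref{main}, goes beyond \cite{HDS} in two directions.
\begin{itemize}
\item Periodicity is no longer needed when $d>2\alpha$. The coefficients may be random with finite range, the drift is an arbitrary bounded field, and the limit theorem holds in almost every medium.
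\item The convergence comes with a rate. It is
\begin{equation}\label{Theta}
\Theta(\e)=\e^\alpha\ \ (\alpha<1),\qquad \Theta(\e)=\e\log^2(e/\e)\ \ (\alpha=1),\qquad\Theta(\e)=\e^{2-\alpha}\ \ (\alpha>1)
\end{equation}
in periodic media of any dimension, and $\e^{-\delta}\Theta(\e)$ for every $\delta>0$ in random media.
\end{itemize}
We use no regularity of the coefficients beyond the well-posedness of a martingale problem. Random media with $d\le2\alpha$ are not covered.

Periodic homogenization of jump processes goes back to \cite{HIT}; see also \cite{Fra,KPZ}. The most general non-symmetric result that we know is due to Chen, Chen, Kumagai and Wang \cite{CCKW1}. They replace the centering condition by a moving frame, as we do, and they allow singular jump measures, which we do not. Their result is qualitative and is restricted to periodic media. For \emph{symmetric} periodic operators the rate \eqref{Theta} was obtained in $L^2$ in \cite{CCKW4,PSSZ}, and refinements appear in \cite{CCKW5,PSSZ2}.

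In random media, the results known to us rest on special structure. The operator is reversible in \cite{CCKW2,KPZ}. The drift is divergence free in \cite{CY,CWY}. The kernels in \cite{Sch,KKM} are even in $z$ and belong to a class for which an Aleksandrov--Bakelman--Pucci estimate is available. The lattice walks of \cite{CCKW3} have independent jump rates and are balanced when $\alpha\ge1$. We know of no earlier result for a general random drift, and of no earlier rate for general non-symmetric stable-like operators, even periodic ones.

Our proof uses the fact that, at every dyadic scale, a fixed proportion of the jumps is uniformly distributed on a cube and ignores the medium. Between two such jumps of size $R$ the path inspects about $R^\alpha$ cells. Two such pieces therefore rarely meet if $R^{2\alpha}\ll R^d$. We turn this observation into a nearly optimal bound on hitting probabilities, and then solve the cell problem one scale at a time. Several ingredients are borrowed. Steps that ignore the medium were used for random walks in \cite{BSZ,CZ}, and intersections of independent paths were used to prove quenched results in \cite{BS}. Bounding correctors through their sensitivity to resampling is the method of \cite{GO,AL}. Our threshold $d>2\alpha$ is the analogue of the threshold $d>4$ in \cite{AL}.

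Section \ref{prelim} states the assumptions and solves the cell problem. Section \ref{result} proves the homogenization theorem and applies it to \eqref{Ae}. Section \ref{examples} contains examples, including those showing optimality. Two routine lemmas are proved in the appendix.

\section{General assumptions and preliminary results}\label{prelim}

The central result of this section is Theorem \ref{cell}. Section \ref{result} uses it only through Corollary \ref{ergodic}.

\subsection{Assumptions}

Let $\pi$ be a probability measure on a Polish space $\mathsf E$. Put $\Omega=\mathsf E^{\Z^d}$ and $\PP=\pi^{\otimes\Z^d}$, with expectation $\EE$ and norms $\|\cdot\|_p$. The shifts are $(\vartheta_y\omega)_{y'}=\omega_{y+y'}$. Write $\square=[0,1)^d$, and let $\fl x\in\Z^d$ be defined by $x\in\fl x+\square$.

A Borel function $f(\omega,x)$ is \emph{stationary} if $f(\omega,x+y)=f(\vartheta_y\omega,x)$ for all $y\in\Z^d$. Given a finite set $\Gamma\subset\Z^d$, it is \emph{$\Gamma$-local} if it is stationary and $f(\omega,x)$ depends on $\omega$ only through the coordinates in $\fl x+\Gamma$. We often omit $\omega$ from the notation.

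\begin{assumption}\label{A1}
The functions $b$ and $k$ are Borel. For some constants $\kappa_1,\kappa_2,\kappa_3>0$ we have $|b|\le\kappa_3$, $0\le k\le\kappa_2$, and $k(\omega,x,z)\ge\kappa_1$ whenever $|z|\ge1$.
\end{assumption}

\begin{assumption}\label{A2}
There is a box $\Delta=[-r_0,r_0]^d\cap\Z^d$ such that $b$ is $\Delta$-local and, for each $z$, the function $k(\cdot,\cdot,z)$ is $\Delta\cup(\fl z+\Delta)$-local.
\end{assumption}

\begin{assumption}\label{A3}
Let $\cS^\omega$ be the operator \eqref{L} with the integral restricted to $B$. For each $\omega$, the martingale problem for $(\cS^\omega,C_c^\infty(\R^d))$ is well posed in the Skorokhod space $\mathcal D=\mathcal D(\R_+;\R^d)$.
\end{assumption}

\begin{assumption}\label{A4}
Either $d>2\alpha$, or $\mathsf E$ is a single point. We call the latter the \emph{periodic case}.
\end{assumption}

\begin{remark}\label{holder}
(i). In the periodic case, Assumption \ref{A2} only says that $b$ and $k$ have period $1$ in $x$. In general it allows random checkerboards and periodic media with random defects. The jump rate may depend on the medium near both ends of the jump.

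(ii). Assumption \ref{A3} holds under the regularity conditions of \cite{HDS}. Suppose that $\kappa_1\le k\le\kappa_2$, that $k$ is H\"older continuous in $x$ uniformly in $z$, and that one of the following holds:
\begin{itemize}
\item $\alpha>1$ and $b$ is bounded and H\"older continuous;
\item $\alpha=1$, $b=0$, and $zk(x,z)$ has integral zero over each sphere centered at $0$;
\item $\alpha<1$ and $b(x)=\int_Bzk(x,z)\nu(dz)$.
\end{itemize}
Then the martingale problem for $\cL^\omega$ is well posed; see \cite{MP} and the results quoted in \cite[Proposition 2.2]{HDS}, which do not need periodicity. Apply this with $k$ replaced by $\kappa_1$ outside $B$. Conditioning the solution to have no jump of length at least $1$ up to time $t$ gives a solution for $\cS^\omega$ on $[0,t]$. Every solution for $\cS^\omega$ arises in this way, because one can add an independent first long jump and continue with the known solution.
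\end{remark}

Throughout, we put $\beta=\alpha/2$. For $\e\in(0,1]$ we let $\rho(\e)$ be $\e^\alpha$, $\e\log(e/\e)$ or $\e$ according as $\alpha<1$, $\alpha=1$ or $\alpha>1$. Then
\[
\Theta(\e)=\e^{-\alpha}\rho(\e)^2,\qquad \e\le\rho(\e)\le\Theta(\e).
\]
Constants $C$ may depend on $d,\alpha,\kappa_1,\kappa_2,\kappa_3,r_0$, on the exponents and the time horizon under discussion, and on the \emph{cardinality} of the set $\Gamma$ below. They never depend on $\omega$, on the starting point or on the scale. Suprema of Borel functions are universally measurable, and we complete all measures accordingly.

\subsection{Jump processes}

By Assumption \ref{A3}, the $\cS^\omega$-process is strong Markov and its law is Borel in $(\omega,x)$; see \cite[Theorems 4.4.2 and 4.4.6]{EK}. We add the long jumps by the usual interlacing. Let $T_0=0$, and let $T_1<T_2<\cdots$ be the points of a Poisson process of rate $\kappa_2\nu(B^c)$. Attach to them independent \emph{marks} $(Z_i,U_i)$ with law proportional to $\nu(dz)\,du$ on $B^c\times(0,\kappa_2)$. On $[T_{i-1},T_i)$ the process $Y$ follows a fresh $\cS^\omega$-process started at $Y_{T_{i-1}}$, and then
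\[
Y_{T_i}=Y_{T_i-}+Z_i\,\ind\{U_i\le k(\omega,Y_{T_i-},Z_i)\}.
\]
The process $Y$ solves the martingale problem for $\cL^\omega$. We write $\P_x^\omega$, or $\P_x$, for the joint law of $Y$ and the marked points when $Y_0=x$.

For $j\ge0$ set
\[
Q_j=[2^j,2^{j+1})^d,\qquad \lambda_j=\kappa_1(2\sqrt d)^{-d-\alpha}2^{-j\alpha},\qquad K_jg(x)=2^{-jd}\int_{Q_j}g(x+z)\,dz.
\]
We say that the index $i$ has \emph{level $j$} if $Z_i\in Q_j$ and $U_i\le\lambda_j2^{-jd}|Z_i|^{d+\alpha}$. The last quantity is at most $\kappa_1$, so the jump is then made whatever the medium. Jumps of level $j$ occur at rate $\lambda_j$ and are uniform on $Q_j$.

Let $n_j$ be the first index of level at least $j$, and let $\tau_j=T_{n_j}$. Put $q=1-2^{-\alpha}$. The time $\tau_j$ is exponential with rate $\Lambda_j=\lambda_j/q$. The mark of $n_j$ is independent of the path on $[0,\tau_j)$, and its level is exactly $j$ with probability $q$.

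Next we record which coordinates of $\omega$ the path inspects. Fix a finite set $\Gamma\subset\Z^d$ containing all lattice points of $[-r_0-2,r_0+2]^d$, and define
\[
\cR_i=\{\fl{Y_s}:T_{i-1}\le s<T_i\},\quad S_i=(\cR_i+\Gamma)\cup(\cR_i+\fl{Z_i}+\Gamma),\quad \Sigma_j=S_1\cup\dots\cup S_{n_j}.
\]
We also need
\[
D_j=\sum_{i\le n_j}\Big(|Z_i|+\sup_{T_{i-1}\le s<T_i}|Y_s-Y_{T_{i-1}}|\Big),\qquad G_j=\max_{i\le n_j}(T_i-T_{i-1}).
\]
By construction,
\begin{equation}\label{geom}
\sup_{s\le\tau_j}|Y_s-Y_0|\le D_j,\qquad \operatorname{dist}(y,\Gamma)\le|Y_0|+D_j+2\sqrt d\quad\text{for }y\in\Sigma_j .
\end{equation}
The next two lemmas are proved in the appendix.

\begin{lemma}\label{moments}
For all $\omega$, $x$, $j\ge0$, $p\ge1$, $t\ge0$ and $\e\in(0,1]$,
\begin{gather}
\E_x|\Sigma_j|^p\le C2^{j\alpha p},\qquad \E_xD_j^\beta\le C2^{j\alpha},\qquad \E_xG_j^p\le C2^{j\alpha},\label{m1}\\
\E_x\sup_{s\le t}|Y_s-x|^\beta\le C(1+t),\qquad \E_x\Big[1\wedge\e\sup_{s\le1}|Y_s-x|\Big]\le C\rho(\e).\label{m2}
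\end{gather}
\end{lemma}

\begin{lemma}\label{local}
Let $\mathcal G_n$ be the $\sigma$-field generated by all the marked points and by $(Y_s)_{s\le T_n}$. If $\omega$ and $\omega'$ agree on $A\subset\Z^d$, then $\P_x^\omega$ and $\P_x^{\omega'}$ agree on the events of $\mathcal G_n$ that are contained in $\{S_1\cup\dots\cup S_n\subset A\}$.
\end{lemma}

Summing over the values of $n_j$ and passing to the complement, we obtain a fact that will be used repeatedly:
\begin{equation}\label{outside}
\P_x^\omega(\Sigma_j\cap A\ne\emptyset)\ \text{ does not depend on }(\omega_y)_{y\in A}.
\end{equation}

\subsection{Hitting probabilities}

In this subsection $d>2\alpha$, and $\eta=\min\{1,(d-2\alpha)/4\}$. We first show that, seen at scale $2^j$, Lebesgue measure is hardly compressed by running the process up to time $\tau_j$. Let $Q_j^*=[-2^{j+1},1-2^j)^d$. This cube has side $2^j+1$, and $x-Q_j\subset\fl x+Q_j^*$ for all $x$. For $y\in\Z^d$ put
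\[
W_j(y)=\int_{\R^d}\P_x(Y_{\tau_j-}\in y+Q_j^*)\,dx,\qquad W_j'(y)=\int_{\R^d}\P_x(y\in\Sigma_j)\,dx .
\]

\begin{lemma}\label{mass}
For all $\delta>0$, $p\ge1$, $j\ge0$ and $y\in\Z^d$,
\[
\PP\big(W_j(y)\vee W'_j(y)>(1+\delta)2^{jd}\big)\le C2^{-jp}.
\]
\end{lemma}

\begin{proof}
We may assume that $R=2^j$ is large. Let $\bar\P=\int_\square\EE\P_x^\omega\,dx$, a probability measure. Splitting $\R^d$ into unit cubes and using stationarity, we get
\begin{equation}\label{transport}
\EE W_j(y)=(R+1)^d,\qquad \EE W'_j(y)=\bar\E|\Sigma_j|\le CR^\alpha\le(R+1)^d.
\end{equation}
Let $W=\int\P_x(H)\,dx$ be either of the two variables, where $H$ is the corresponding event. Put $N=R^{\alpha+\eta}$, and write $W=W^\flat+W^\sharp$ according as $|\Sigma_j|\le N$ or $|\Sigma_j|>N$. As in \eqref{transport}, $\EE W^\sharp$ equals either $(R+1)^d\,\bar\P(|\Sigma_j|>N)$ or $\bar\E[|\Sigma_j|;|\Sigma_j|>N]$. By \eqref{m1} and Markov's inequality, $\PP(W^\sharp>1)\le CR^{-p}$.

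Next, $W^\flat=\sum_{|A|\le N}W_A$, where $W_A=\int\P_x(H,\Sigma_j=A)\,dx$. By Lemma \ref{local}, $W_A$ depends only on the coordinates in $A$. For any finite set $A$,
\begin{equation}\label{split}
W^\flat\le\sum_{A':\,A'\cap A=\emptyset}W_{A'}+\int_{\R^d}\P_x(\Sigma_j\cap A\neq\emptyset)\,dx .
\end{equation}
By \eqref{outside}, the right side is independent of the coordinates in $A$. By \eqref{transport}, its mean is at most $(R+1)^d+C|A|R^\alpha$.

Now expand $(W^\flat)^{n+1}=\sum W_{A_1}\cdots W_{A_n}W^\flat$. In each term, bound the last factor by \eqref{split} with $A=A_1\cup\dots\cup A_n$, so that $|A|\le nN$. Independence gives
\[
\EE (W^\flat)^{n+1}\le\big((R+1)^d+CnNR^\alpha\big)\,\EE(W^\flat)^n .
\]
For $n\le R^\eta$ we have $nNR^\alpha\le R^{d-2\eta}$, so the bracket is at most $(1+\delta/4)R^d$. Markov's inequality for the moment of order $\lceil R^\eta\rceil$ yields
\[
\PP\big(W^\flat>(1+\delta/2)R^d\big)\le\Big(\frac{1+\delta/4}{1+\delta/2}\Big)^{R^\eta}\le CR^{-p}.\qedhere
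\]
\end{proof}

Define the hitting probability from a uniform starting point in $Q_j$ by
\[
h_j(y)=2^{-jd}\int_{Q_j}\P_x(y\in\Sigma_j)\,dx.
\]
By \eqref{m1}, $\sum_yh_j(y)\le C2^{j\alpha}$. The following bound therefore makes $\sum_yh_j(y)^2$ small.

\begin{proposition}\label{hit}
For all $p\ge1$ and $J\ge0$, we have $\PP\big(\sup_yh_J(y)>2^{-J(\alpha+2\eta)}\big)\le C2^{-Jp}$.
\end{proposition}

\begin{proof}
We may assume that $J$ is large. Choose $\delta\in(0,1)$ such that $2^{-\alpha}-q\delta\ge2^{-\alpha-\eta/2}$ and $\delta d\le\eta/2$, and put $j_0=\fl{\delta J}$. Let $r=2^{2dJ/\beta}$, let $V$ be the open ball of radius $2r$ about $0$, and let
\[
V'=\{y\in\Z^d:\operatorname{dist}(y,\Gamma)\le2r+2\sqrt d\}.
\]
Since $|V'|\le Cr^d$, Lemma \ref{mass} with a large exponent shows that, outside an event of probability at most $C2^{-Jp}$,
\begin{equation}\label{good}
W_j(y)\vee W_j'(y)\le(1+\delta)2^{jd}\qquad\text{for all }y\in V',\ j_0\le j\le J.
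\end{equation}
Fix $\omega$ satisfying \eqref{good}, and fix $y\in V'$. Put
\[
H_j(x)=\P_x(y\in\Sigma_j,\ Y_s\in V\text{ for all }s<\tau_j),\qquad M_j=\int_{\R^d} H_j(x)\,dx.
\]
The function $H_j$ vanishes outside $V$, so $M_j<\infty$. On the event defining $H_{j+1}$, either $y\in\Sigma_j$, or $n_j$ has level exactly $j$ and the same event occurs for the path restarted at $\tau_j$. Hence
\[
H_{j+1}(x)\le H_j(x)+q\,\E_x\big[K_jH_{j+1}(Y_{\tau_j-})\big].
\]
Integrating in $x$ and using \eqref{good}, we obtain for $j_0\le j<J$
\[
M_{j+1}\le M_j+q\int_VH_{j+1}(x')\,2^{-jd}W_j(\fl{x'})\,dx'\le M_j+q(1+\delta)M_{j+1}.
\]
By the choice of $\delta$, this gives $M_{j+1}\le2^{\alpha+\eta/2}M_j$. Also $M_{j_0}\le W'_{j_0}(y)\le2^{1+\eta J/2}$. Therefore $M_J\le2^{1+(\alpha+\eta)J}$.

If $Y_0\in Q_J$ and $D_J<r$, then by \eqref{geom} the path stays in $V$ up to time $\tau_J$, and $\Sigma_J\subset V'$. By \eqref{m1}, $\P_x(D_J\ge r)\le C2^{J(\alpha-2d)}$. So, for every $y\in\Z^d$,
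\[
h_J(y)\le2^{1+J(\alpha+\eta-d)}+C2^{J(\alpha-2d)}.
\]
Since $\alpha+\eta-d\le-\alpha-3\eta$, this is at most $2^{-J(\alpha+2\eta)}$ for large $J$.
\end{proof}

\subsection{Nonlocal Poisson equation}

For a stationary function $g$, write $[g]_p=\|\sup_{x\in\square}|g(\cdot,x)|\|_p$. Bounding a supremum over unit cubes by a sum of $p$-th powers gives
\begin{equation}\label{weight}
\Big\|\sup_{x\in\R^d}\frac{|g(\cdot,x)|}{(1+|x|)^\theta}\Big\|_p\le C[g]_p\qquad\text{if }\theta p\ge d+1.
\end{equation}
We now solve the cell problem $-\cL^\omega\chi=f-\mu(f)$ in integrated form. The constant $\mu(f)$ is one of the unknowns.

\begin{theorem}\label{cell}
Suppose that Assumptions \ref{A1}--\ref{A4} hold, and let $f$ be $\Gamma$-local with $|f|\le1$. Then there are a number $\mu(f)$ and a stationary function $\chi$, with $[\chi]_p\le C$ for each $p<\infty$, such that for $\PP$-a.e.\ $\omega$,
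\begin{equation}\label{poisson}
\E_x\int_0^t\big(f(Y_s)-\mu(f)\big)ds=\chi(x)-\E_x\chi(Y_t)\qquad\text{for all }x\in\R^d,\ t\ge0.
\end{equation}
In the periodic case $|\chi|\le C$.
\end{theorem}

\begin{proof}
\emph{Step 1: a recursion over scales.} The function $u_j(x)=\E_x\int_0^{\tau_j}f(Y_s)ds$ is stationary, and $|u_j|\le1/\Lambda_j$. Let $\mathcal I_j$ be the set of indices $i<n_{j+1}$ of level $j$. Its cardinality is geometric with mean $2^\alpha-1$. Cutting $[0,\tau_{j+1})$ at the times $T_i$, $i\in\mathcal I_j$, gives
\[
u_{j+1}(x)=u_j(x)+\E_x\sum_{i\in\mathcal I_j}K_ju_j(Y_{T_i-}).
\]
Define the numbers $c_j=\EE K_ju_j(0)$ and $a_j=(2^\alpha-1)\sum_{l<j}c_l$, so that $|a_j|\le C2^{j\alpha}$. The stationary functions $\chi_j=u_j-a_j$ and $\psi_j=K_ju_j-c_j$ satisfy
\begin{equation}\label{rec}
\chi_{j+1}(x)-\chi_j(x)=\E_x\sum_{i\in\mathcal I_j}\psi_j(Y_{T_i-}).
\end{equation}
In the periodic case $\psi_j=0$, because $Q_j$ has integer side. Then $\chi_j=u_0$ for all $j$; we put $\chi=u_0$ and go to Step 4.

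Otherwise $d>2\alpha$. Fix $\theta\in(0,\beta/8]$ so small that, with $m=\beta/\theta$,
\begin{equation}\label{theta}
8\theta+4(\alpha+2\eta)/m\le\eta .
\end{equation}
It suffices to consider $p\ge(d+1)/\theta$. By the Cauchy--Schwarz inequality and \eqref{m1}, we have $\E_x[|\mathcal I_j|(1+D_{j+1})^\theta]\le C2^{2\theta j}$. So \eqref{rec}, \eqref{geom} and \eqref{weight} give
\begin{equation}\label{step1}
[\chi_{j+1}-\chi_j]_p\le C2^{2\theta j}[\psi_j]_p .
\end{equation}

\emph{Step 2: the effect of one coordinate.} Let $\P^\omega=2^{-jd}\int_{Q_j}\P_x^\omega dx$, and let
\[
F(\omega)=K_ju_j(\omega,0)=\E^\omega\int_0^{\tau_j}f(\omega,Y_s)\,ds.
\]
Let $\omega'$ be an independent copy of $\omega$, and let $\omega^y$ be $\omega$ with $\omega_y$ replaced by $\omega'_y$. Denote by $\sigma$ the first index $i$ with $y\in S_i$. By the Markov property at $T_\sigma$,
\begin{align*}
F(\omega)={}&\E^\omega\Big[\sum_{i\le n_j,\ i<\sigma}\int_{T_{i-1}}^{T_i}f(\omega,Y_s)ds\Big]+a_j\P^\omega(\sigma<n_j)\\
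&+\E^\omega\Big[\int_{T_{\sigma-1}}^{T_\sigma}f(\omega,Y_s)ds;\ \sigma\le n_j\Big]+\E^\omega\big[\chi_j(\omega,Y_{T_\sigma});\ \sigma<n_j\big].
\end{align*}
The first two terms do not depend on $\omega_y$. This follows from Lemma \ref{local} with $A=\Z^d\setminus\{y\}$, applied on the events $\{i<\sigma\}$ and $\{\sigma\ge n_j\}$, and from the $\Gamma$-locality of $f$.

Put $\zeta(\omega)=1+\sup_x|\chi_j(\omega,x)|(1+|x|)^{-\theta}$. By \eqref{geom}, H\"older's inequality with exponent $m$, and \eqref{m1}, the last two terms are bounded in absolute value by
\[
C\zeta(\omega)\,\E^\omega\big[G_j+(2^j+D_j)^\theta;\ y\in\Sigma_j\big]\le C\zeta(\omega)2^{2\theta j}h_j(y)^{1-1/m}.
\]
By \eqref{outside}, $h_j(y)$ takes the same value at $\omega$ and at $\omega^y$. Hence
\begin{equation}\label{sens}
|F(\omega)-F(\omega^y)|\le C2^{2\theta j}\big(\zeta(\omega)+\zeta(\omega^y)\big)h_j(y)^{1-1/m}.
\end{equation}

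\emph{Step 3: concentration.} We use the moment form of the Efron--Stein inequality \cite[Theorem 2]{BBLM}. For $p\ge2$ it gives
\[
\|F-\EE F\|_p\le C\|\mathcal V^{1/2}\|_p,\qquad \mathcal V=\sum_y|F(\omega)-F(\omega^y)|^2,
\]
where the second norm is taken over $(\omega,\omega')$. It extends from finitely to countably many coordinates by martingale convergence and Jensen's inequality.

Let $w(y)=1+\operatorname{dist}(y,\Gamma)$ and $\zeta_*=\zeta(\omega)+\sup_y\zeta(\omega^y)w(y)^{-\theta}$. Each $\omega^y$ has law $\PP$, and $\sum_yw(y)^{-\theta p}\le C$. With \eqref{weight}, this gives $\|\zeta_*\|_p\le C(1+[\chi_j]_p)$. We also have the deterministic bound $\zeta_*\le C2^{j\alpha}$.

By \eqref{geom}, \eqref{m1} and Markov's inequality, $w(y)^\beta h_j(y)\le C2^{j\alpha}$. Raising this to the power $2/m$ gives $w(y)^{2\theta}h_j(y)^{2/m}\le C2^{4\theta j}$. So \eqref{sens} implies
\[
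\mathcal V\le C2^{8\theta j}\zeta_*^2\sum_yh_j(y)^{2-4/m}\le C2^{(8\theta+\alpha)j}\zeta_*^2\Big(\sup_yh_j(y)\Big)^{1-4/m}.
\]
Outside the exceptional event of Proposition \ref{hit}, \eqref{theta} gives $\mathcal V\le C2^{-\eta j}\zeta_*^2$. On that event $\mathcal V\le C2^{(8\theta+3\alpha)j}$, while its probability decays faster than any power of $2^{-j}$. Since $F-\EE F=\psi_j(0)$, we conclude that
\[
\|\psi_j(0)\|_p\le C2^{-\eta j/2}(1+[\chi_j]_p).
\]
For $x\in\square$ we have $\psi_j(x)-\psi_j(0)=K_j\chi_j(x)-K_j\chi_j(0)$. The symmetric differences of $x+Q_j$ and $Q_j$ all lie in one fixed union of $C2^{j(d-1)}$ unit cubes. Hence $[\psi_j]_p\le\|\psi_j(0)\|_p+C2^{-j}[\chi_j]_p$. Inserting these bounds into \eqref{step1} and using $2\theta\le\eta/4$, we get
\[
[\chi_{j+1}-\chi_j]_p\le C2^{-\eta j/4}\big(1+[\chi_j]_p\big).
\]
Thus $1+[\chi_j]_p\le(1+\Lambda_0^{-1})\prod_{l\ge0}(1+C2^{-\eta l/4})\le C$, and consequently $\sum_j[\chi_{j+1}-\chi_j]_p\le C$. By \eqref{weight}, almost surely $\chi_j$ converges in the norm $\sup_x|\cdot|(1+|x|)^{-\theta}$. The limit $\chi$ is stationary and $[\chi]_p\le C$.

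\emph{Step 4: the equation.} By the Markov property at time $t$,
\[
\chi_j(x)=\E_x\int_0^{t\wedge\tau_j}f(Y_s)ds+\E_x[\chi_j(Y_t);\tau_j>t]-a_j(1-e^{-\Lambda_jt}).
\]
The numbers $\Lambda_ja_j$ are bounded. Let $\mu(f)$ be their limit along a subsequence. Passing to the limit along it, with \eqref{m2} providing domination, gives \eqref{poisson}.
\end{proof}

For $\delta\in(0,1)$ and a bounded local function $f$, define
\[
\mathcal X_\delta(f)=\sup_{x,t}\ (1+|x|+t)^{-\delta}\,\Big|\E_x\int_0^t\big(f(Y_s)-\mu(f)\big)ds\Big| .
\]
Combining \eqref{poisson}, \eqref{weight} with $\theta=\delta\beta$, and \eqref{m2}, we get
\begin{equation}\label{X}
\|\mathcal X_\delta(f)\|_p\le C\sup|f|\qquad\text{for each }p<\infty.
\end{equation}
In particular,
\begin{equation}\label{mu}
\Big|\mu(f)-\frac1t\,\EE\E_0\int_0^tf(Y_s)ds\Big|\le Ct^{-1/2}\sup|f|,\qquad t\ge1 .
\end{equation}
So $\mu$ is uniquely determined, linear and monotone. In the periodic case it is integration against the invariant distribution of $Y$ on the torus. We define the averaged coefficients by
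\[
\bar b=\mu(b),\qquad \bar k(z)=\mu\big(k(\cdot,\cdot,z)\big).
\]
By \eqref{mu}, $\bar k$ is Borel and $(\bar b,\bar k)$ satisfies Assumption \ref{A1}.

We need to average all the coefficients at once. Let $\phi_\e(z)=\e|z|^2$ on $B$ and $\phi_\e(z)=1\wedge\e|z|$ on $B^c$, so that $\e+\int\phi_\e\,d\nu\le C\rho(\e)$. For a pair $\ba=(\xi,\phi)$ consisting of a vector and a Borel function, put
\[
|\ba|_\e=\frac{|\xi|}{\e}\vee\sup_{z\ne0}\frac{|\phi(z)|}{\phi_\e(z)},\qquad
F_\ba(x)=\xi\cdot(b(x)-\bar b)+\int\phi(z)\big(k(x,z)-\bar k(z)\big)\nu(dz).
\]
Then $F_\ba$ is linear in $\ba$, and $|F_\ba|\le C\rho(\e)|\ba|_\e$.

\begin{corollary}\label{ergodic}
For each $\delta\in(0,\beta)$ there is a random variable $\cZ\ge1$, with $\|\cZ\|_p\le C$ for each $p<\infty$, such that for all $\e\in(0,1]$, $x$, $t$ and $\ba$ with $|\ba|_\e<\infty$,
\begin{equation}\label{key}
\Big|\E_x\int_0^tF_\ba(Y_s)ds\Big|\le\cZ\,\e^{-\delta}\rho(\e)\,|\ba|_\e\,(1+|x|+t)^\delta .
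\end{equation}
In the periodic case \eqref{key} holds with $\delta=0$ and $\cZ=C$.
\end{corollary}

\begin{proof}
Let $\gamma=(\alpha\wedge1)-\delta$. Then $\phi_\e(z)\le\e^\gamma(|z|^2\wedge|z|^\gamma)$ and $\e\le\e^\gamma\le\e^{-\delta}\rho(\e)$. By Fubini's theorem, \eqref{key} holds with
\[
\cZ=1+\sum_{l=1}^d\mathcal X_\delta(b^l)+\int(|z|^2\wedge|z|^\gamma)\,\mathcal X_\delta\big(k(\cdot,\cdot,z)\big)\,\nu(dz).
\]
Each $k(\cdot,\cdot,z)$ is $\Gamma$-local for a set $\Gamma$ whose cardinality is bounded uniformly in $z$. Since $\gamma<\alpha$, the moment bound follows from \eqref{X} and Minkowski's inequality. In the periodic case, use instead \eqref{poisson} with $|\chi|\le C$ and the bound $\e+\int\phi_\e\,d\nu\le C\rho(\e)$.
\end{proof}

\section{Homogenization result}\label{result}

Let $(b_\e,k_\e)$, $\e\in(0,1]$, be coefficients satisfying Assumptions \ref{A1}--\ref{A4} with common constants. Let $Y^\e$ be the associated process started at $0$, and let $\mu_\e$, $\bar b_\e$, $\bar k_\e$ be the associated averages. Put
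\[
X^\e_t=\e Y^\e_{t/\e^\alpha},\qquad \bar\kappa_\e(z)=\bar k_\e(z/\e),\qquad v_\e=\e^{1-\alpha}\Big(\bar b_\e+\int_{1\le|z|<1/\e}z\,\bar k_\e(z)\,\nu(dz)\Big).
\]
Both $\bar\kappa_\e$ and $v_\e$ are deterministic. L\'evy triplets refer to the truncation $z\ind_B(z)$, and $\bar X^\e$ is the L\'evy process with triplet $(v_\e,0,\bar\kappa_\e\nu)$.

\begin{theorem}\label{main}
Suppose that Assumptions \ref{A1}--\ref{A4} hold with constants independent of $\e$.

(i). For all $T,\delta>0$ there are random variables $\mathcal C_\e$, with $\sup_\e\EE\,\mathcal C_\e^p<\infty$ for each $p<\infty$, such that for all $g\in C_b^2(\R^d)$,
\begin{equation}\label{rate}
\sup_{t\le T}\big|\E_0^\omega g(X_t^\e)-\E g(\bar X^\e_t)\big|\le\mathcal C_\e(\omega)\,\e^{-\delta}\,\Theta(\e)\,\|g\|_{C^2}.
\end{equation}
If the coefficients do not depend on $\e$, neither does $\mathcal C_\e$. In the periodic case \eqref{rate} holds with $\delta=0$ and $\mathcal C_\e=C$.

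(ii). Suppose also that $\bar\kappa_\e\to\bar\kappa$ weak-$*$ in $L^\infty(\R^d)$, and let $\bar X$ be the L\'evy process with triplet $(0,0,\bar\kappa\nu)$. Then for $\PP$-a.e.\ $\omega$, under $\P_0^\omega$,
\[
(X^\e_t-v_\e t)_{t\ge0}\ \Rightarrow\ \bar X\qquad\text{in }\mathcal D .
\]
If the coefficients are periodic or do not depend on $\e$, this holds as $\e\to0^+$. In general it holds along any fixed sequence with $\sum_n\e_n^r<\infty$ for some $r>0$, and therefore also in $\PP$-probability as $\e\to0^+$.
\end{theorem}

\begin{proof}
We write $Y=Y^\e$ and $\rho=\rho(\e)$. We apply Corollary \ref{ergodic} to $(b_\e,k_\e)$ with a small $\delta$, or with $\delta=0$ in the periodic case. The resulting variable $\cZ$ depends on $\e$ only through the coefficients. Let $N=\lceil T\e^{-\alpha}\rceil$ and $\Xi=1+N+\sup_{s\le N}|Y_s|$. By \eqref{m2},
\begin{equation}\label{Xi}
(\E_0\Xi^\beta)^{\delta/\beta}\le C\e^{-2\delta}.
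\end{equation}

(i). Assume $\|g\|_{C^2}\le1$ and put $t'=t\e^{-\alpha}$. Let $\bar\cL$ be the operator \eqref{L} with the constant coefficients $(\bar b_\e,\bar k_\e)$, and let $\bar Y$ be the L\'evy process it generates. Then $\bar X^\e$ has the law of $(\e\bar Y_{t/\e^\alpha})_{t\ge0}$. The function $u(s,x)=\E g(\e x+\e\bar Y_{t'-s})$ is of class $C_b^{1,2}$ and solves $\partial_su+\bar\cL u=0$. By It\^o's formula,
\begin{equation}\label{duhamel}
\E_0g(X_t^\e)-\E g(\bar X_t^\e)=\E_0\int_0^{t'}(\cL^\omega-\bar\cL)u(s,Y_s)\,ds=\E_0\int_0^{t'}F_{\ba(s,Y_s)}(Y_s)\,ds,
\end{equation}
where
\[
\ba(s,x)=\big(\nabla u(s,x),\ z\mapsto u(s,x+z)-u(s,x)-\ind_B(z)\,z\cdot\nabla u(s,x)\big).
\]
Taylor's formula gives $|\ba(t',x)|_\e\le C$ and $|\ba(t',x)-\ba(t',x')|_\e\le C\e+C(1\wedge\e|x-x'|)$. For $z\in B$ we use here only that the second component is at most $C\e^2|z|^2=C\e\phi_\e(z)$. Since $\ba(s,x)=\E\,\ba(t',x+\bar Y_{t'-s})$, we get $|\ba(s,x)|_\e\le C$. Applying \eqref{m2} to both $Y$ and $\bar Y$, we also get
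\begin{equation}\label{slow}
\E_0|\ba(s,Y_s)-\ba(s',Y_{s'})|_\e\le C\rho\qquad\text{if }|s-s'|\le1 .
\end{equation}

Put $\ba_n=\ba(n,Y_n)$ for integers $0\le n<t'$, and $\ba_{-1}=0$. By \eqref{slow}, replacing $\ba(s,Y_s)$ by $\ba_{\fl s}$ changes \eqref{duhamel} by at most $Ct'\rho^2\le C\Theta(\e)$. By linearity,
\[
\int_0^{t'}F_{\ba_{\fl s}}(Y_s)\,ds=\sum_{0\le n<t'}\int_n^{t'}F_{\ba_n-\ba_{n-1}}(Y_s)\,ds .
\]
The pair $\ba_n-\ba_{n-1}$ is known at time $n$. By the Markov property and \eqref{key}, the expectation of this sum is at most
\[
\cZ\e^{-\delta}\rho\sum_{0\le n<t'}\E_0\big[|\ba_n-\ba_{n-1}|_\e\,\Xi^\delta\big]
\]
in absolute value. By \eqref{Xi}, the term $n=0$ is at most $C\e^{-2\delta}$. By H\"older's inequality, \eqref{Xi}, \eqref{slow} and the boundedness of $|\ba_n|_\e$, each other term is at most $C\e^{-2\delta}\rho^{1-\delta/\beta}$. Since $\e\le\rho\le\Theta(\e)$, the total is at most $C\cZ\e^{-(3+1/\beta)\delta}\Theta(\e)$. Renaming $\delta$ proves (i).

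(ii). Let $\ba$ be deterministic with $|\ba|_\e\le1$. Put $I_s=\int_0^sF_\ba(Y_r)dr$ and $\Psi_s(x)=\E_xI_s$. By the Markov property, \eqref{key} and \eqref{Xi},
\[
\E_0I_N^2=2\,\E_0\int_0^NF_\ba(Y_s)\Psi_{N-s}(Y_s)\,ds\le C\cZ\e^{-3\delta}\Theta(\e).
\]
The sequence $I_n+\Psi_{N-n}(Y_n)$, $0\le n\le N$, is a martingale with terminal value $I_N$. Moreover $|I_s-I_{\fl s}|\le C\rho$. By Doob's inequality, \eqref{key} and \eqref{Xi},
\begin{equation}\label{max}
\E_0\sup_{s\le N}|I_s|\le C\rho+2(\E_0I_N^2)^{1/2}+C\cZ\e^{-3\delta}\rho\le C\cZ\e^{\delta},
\end{equation}
provided $\delta>0$ is so small that $\e^{-3\delta}\Theta(\e)^{1/2}\le C\e^\delta$. In the periodic case we get the bound $C\Theta(\e)^{1/2}$ instead. In each situation listed in the theorem, the bound tends to $0$ for a.e.\ $\omega$. For a general family this holds because $\sum_n\EE(\cZ\e_n^\delta)^{r/\delta}<\infty$. Fix such an $\omega$; the exceptional set does not depend on $\ba$ or $T$.

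Let $\mathsf h$ be a continuous truncation function with $\mathsf h(z)=z$ on $B$. We use the following criterion \cite[Theorem VIII.2.17]{JS}. Semimartingales converge in law to a L\'evy process if three quantities converge in probability to their counterparts for the limit: the first characteristic, locally uniformly in time; the modified second characteristic; and the integral against the third characteristic of each bounded continuous $\varphi$ vanishing near $0$.

Each scalar component of these quantities for $X^\e$ differs from the one for $\bar X^\e$ by $\int_0^{t/\e^\alpha}F_\ba(Y_s)ds$, where $\ba$ is respectively
\[
\big(\e e_l,\ \mathsf h_l(\e z)-\e z_l\ind_B(z)\big),\qquad\big(0,\ \mathsf h_l(\e z)\mathsf h_{l'}(\e z)\big),\qquad\big(0,\ \varphi(\e z)\big).
\]
In each case $|\ba|_\e$ is bounded uniformly in $\e$. By \eqref{max}, these differences tend to $0$ in probability, locally uniformly in $t$. Subtracting $v_\e t$ from both processes does not change them.

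Finally, the three quantities for $\bar X^\e_t-v_\e t$ equal $t$ times the integrals of $\mathsf h_l(z)-z_l\ind_B(z)$, $\mathsf h_l\mathsf h_{l'}$ and $\varphi$ against $\bar\kappa_\e\nu$. These functions lie in $L^1(\nu)$, so the integrals converge to those against $\bar\kappa\nu$. This proves (ii).
\end{proof}

We now return to the operators \eqref{Ae} and verify the hypothesis of (ii) from conditions on the coefficients.

\begin{corollary}\label{HDS}
Suppose that Assumption \ref{A4} holds. Let $b$, $c$ and $\kappa$ in \eqref{Ae} be bounded Borel functions that are $\Delta$-local in $(\omega,x)$ and H\"older continuous in $x$, uniformly in the other variables. Assume that $\kappa\ge\kappa_1>0$. If $\alpha=1$, assume that $\int_{\partial B}\xi\,\kappa(x,r_1\xi,r_2\xi)d\xi=0$ for all $r_1,r_2>0$. Assume finally that, for all $\omega$ and $x$, as $\e\to0^+$,
\begin{equation}\label{limits}
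\kappa(x,\e z,z)\to k_0(x,z)\ \text{ for each }z,\qquad \kappa(x,\cdot,\cdot/\e)\to\kappa_\infty(x,\cdot)\ \text{ weak-$*$ in }L^\infty(\R^d).
\end{equation}
Then the process $X^\e$ generated by $\mathcal A^\e$ and started at $0$ satisfies \eqref{rate}. Moreover, in the sense of Theorem \ref{main}(ii), the process $X^\e_t-\ind_{\{\alpha>1\}}\e^{1-\alpha}\mu_\e(b)\,t$ converges to the L\'evy process with triplet
\[
\Big(\ind_{\{\alpha<1\}}\int_Bz\bar\kappa(z)\nu(dz)+\ind_{\{\alpha>1\}}\mu_0(c),\ 0,\ \bar\kappa\nu\Big).
\]
Here $\mu_0$ is the average associated with the limit $(b_0,k_0)$ of the microscopic coefficients, and $\bar\kappa$ is determined by $\int\varphi\bar\kappa\,dz=\mu_0\big(\int\varphi(z)\kappa_\infty(\cdot,z)dz\big)$ for $\varphi\in L^1(\R^d)$.
\end{corollary}

\begin{proof}
The microscopic coefficients are $k_\e(x,z)=\kappa(x,\e z,z)$ and
\[
b_\e=\ind_{\{\alpha<1\}}\int_Bzk_\e\,d\nu+\ind_{\{\alpha>1\}}\Big(b+\e^{\alpha-1}c-\int_{1\le|z|<1/\e}zk_\e\,d\nu\Big).
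\]
They are bounded and H\"older continuous in $x$, uniformly in $\e$. They converge pointwise, and hence locally uniformly in $x$, to a pair $(b_0,k_0)$. By Remark \ref{holder}(ii), Assumptions \ref{A1}--\ref{A3} hold for all $\e\in[0,1]$, and the martingale problems for the corresponding operators $\cL_\e^\omega$ are well posed. Thus Theorem \ref{main}(i) applies.

For fixed $\omega$ the processes $Y^\e$ are tight, by Assumption \ref{A1}. For $g\in C_c^\infty$, the functions $\cL_\e^\omega g$ converge boundedly and locally uniformly to the continuous function $\cL_0^\omega g$. Every limit point therefore solves the martingale problem for $\cL_0^\omega$, and so $Y^\e\Rightarrow Y^0$.

Let $f_\e$ be $\Delta$-local, uniformly bounded and equicontinuous in $x$, with $f_\e\to f_0$ pointwise. Then $\EE\E_0\int_0^tf_\e(Y_s^\e)ds\to\EE\E_0\int_0^tf_0(Y^0_s)ds$ for each $t$. Since \eqref{mu} is uniform in $\e$, it follows that
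\begin{equation}\label{stab}
\mu_\e(f_\e)\to\mu_0(f_0).
\end{equation}
By \eqref{mu}, $\mu_\e$ also commutes with integration in $z$. Taking $f_\e=\int\varphi(z)\kappa(\cdot,z,z/\e)dz$ in \eqref{stab} shows that $\bar\kappa_\e\to\bar\kappa$ weak-$*$. Finally, $v_\e$ equals $\int_Bz\bar\kappa_\e\,d\nu$ if $\alpha<1$, it equals $0$ if $\alpha=1$, and it equals $\e^{1-\alpha}\mu_\e(b)+\mu_\e(c)$ if $\alpha>1$. Since $\mu_\e(c)\to\mu_0(c)$ by \eqref{stab}, Theorem \ref{main}(ii) gives the result.
\end{proof}

\begin{remark}
(i). The family $\bar\kappa_\e$ is weak-$*$ relatively compact, and different limit points give different L\'evy measures. So the hypothesis of Theorem \ref{main}(ii) is also necessary for its conclusion.

(ii). The first limit in \eqref{limits} is assumed in \cite{HDS}. The second is the property derived there from local periodicity, with $\kappa_\infty(x,z)=\int_{\mathbb T^d}\kappa_0(x,z,u)du$ in their notation. In the periodic case our $\bar\kappa$ is therefore theirs, and so is the limiting drift when $\alpha\le1$ or $b=0$.

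(iii). For $\alpha>1$ and $b\ne0$, \cite{HDS} also requires $\mu_0(b)=0$ and a rate in the first limit of \eqref{limits}. We need neither, because we keep the exact velocity $\e^{1-\alpha}\mu_\e(b)$. To compare the two statements, let $\hat b$ be the classical periodic solution of $\cL_0\hat b=-b$ from \cite{HDS}. Since $\mu_\e(\cL_\e\hat b)=0$, the velocity equals $\e^{1-\alpha}\mu_\e((\cL_\e-\cL_0)\hat b)$. If $\kappa(x,z,u)=\kappa(x,u)$, this is
\[
\mu_\e\Big(\Big(c+\int_{B^c}z\,\kappa(\cdot,z/\e)\,\nu(dz)\Big)\cdot\nabla\hat b\Big),
\]
and \eqref{stab} recovers the drift of \cite{HDS}. For general $\kappa$ the difference $k_\e-k_0$ enters as well, and we make no claim about the limit of the velocity.
\end{remark}

\section{Examples and comparisons}\label{examples}

We give two applications and then discuss optimality. Below, $L$ denotes the isotropic stable process with L\'evy measure $\nu$.

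\begin{example}[L\'evy flights in a random force field]
Let $1<\alpha<2$ and $d>2\alpha$. Consider
\[
dY_t=b(\omega,Y_t)\,dt+dL_t,\qquad Y_0=0,
\]
with $b$ bounded, $\Delta$-local and H\"older continuous. Here $\bar k\equiv1$. By Theorem \ref{main}, for a.e.\ $\omega$,
\[
\big(\e Y_{t/\e^\alpha}-\e^{1-\alpha}\mu(b)\,t\big)_{t\ge0}\Rightarrow L\qquad\text{as }\e\to0^+.
\]
However strong the field is, its only macroscopic effect is a deterministic velocity. For $d\ge4$ this covers every $\alpha\in(1,2)$. Divergence-free fields in general ergodic media are treated in \cite{CY}.
\end{example}

\begin{example}[Rates depending on both ends of the jump]
Let $d>2\alpha$, $b=0$, $k=1$ on $B$, and
\[
k(\omega,x,z)=\mathsf K\big(\omega_{\fl x},\,\omega_{\fl x+\fl z},\,z/|z|\big)\quad\text{on }B^c,
\]
where $\mathsf K$ is any Borel function with values in $[\kappa_1,\kappa_2]$. This kernel need not be continuous, reversible or even in $z$. For $\varphi\in L^1(\R^d)$, the function $\int\varphi(z)k(\omega,x,z/\e)dz$ is constant on each unit cell. By the weak law of large numbers it converges in probability to $\int\varphi(z)\kappa_\infty(\omega,x,z)dz$, where
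\[
\kappa_\infty(\omega,x,z)=\int\mathsf K(\omega_{\fl x},s,z/|z|)\,\pi(ds).
\]
By \eqref{m2} and \eqref{mu}, $\bar\kappa_\e$ converges weak-$*$ to $\bar\kappa(z)=\mu(\kappa_\infty(\cdot,\cdot,z))$. This function depends only on $z/|z|$, so the almost sure limit in Theorem \ref{main}(ii) is an $\alpha$-stable process.
\end{example}

\begin{example}[The exponent of the rate is optimal]
Let $b=0$ and $k(x,z)=a(x)\ind_{B^c}(z)$, where $a$ is periodic, non-constant and takes values in $[\kappa_1,\kappa_2]$. After a translation, $a(0)\ne\mu(a)$. We have $\int_{B^c}(1-\cos\e z_1)\nu(dz)\sim c_*\e^\alpha$ for some $c_*>0$. For $g(x)=\cos x_1$ and $t=s\e^\alpha$, Dynkin's formula gives
\[
\e^{-\alpha}\big(\E_0g(X^\e_t)-\E g(\bar X_t^\e)\big)\to-c_*\,\E_0\int_0^s\big(a(Y_r)-\mu(a)\big)dr .
\]
The limit is nonzero for small $s>0$. So the left side of \eqref{rate} is at least of order $\e^\alpha$.

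Now let $\alpha>1$, $d\ge2$, $k\equiv1$ and $b(x)=\cos(2\pi x_1)e_2$. Then $\mu(b)=0$ and $Y_t=L_t+I_te_2$, where $I_t=\int_0^t\cos(2\pi L^1_s)ds$. Represent $L$ as a Brownian motion time-changed by an $\alpha/2$-stable subordinator $\mathsf S$. Take $g(x)=\cos x_2$ and $t'=\e^{-\alpha}$. Conditioning on $\mathsf S$ and $L^1$ gives
\[
\E g(\bar X_1^\e)-\E_0g(X_1^\e)=\E\big[e^{-\e^2\mathsf S_{t'}/2}\big(1-\cos(\e I_{t'})\big)\big].
\]
The law of $\e^2\mathsf S_{t'}$ does not depend on $\e$. The process $L^1$ modulo $1$ is uniformly ergodic and has $\cos2\pi x_1$ as an eigenfunction, so $I_{t'}/\sqrt{t'}$ has a nondegenerate Gaussian limit. The integrand is nonnegative, and with probability at least $1/2$ it exceeds a constant times $\e^2t'=\e^{2-\alpha}$.

Hence $\Theta$ cannot be improved for $\alpha\ne1$. For $\alpha=1$ it is optimal up to the logarithmic factor.
\end{example}

\begin{example}[The dimension threshold]
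Let $b=0$, $k\equiv1$ and $f(\omega,x)=\omega_{\fl x}$, where the $\omega_y$ are independent symmetric signs. Then $Y=L$ is independent of $\omega$. If \eqref{poisson} had a stationary solution with $[\chi]_2<\infty$, the variance of $\E_0\int_0^tf(Y_s)ds$ would be bounded in $t$. But this variance increases to $\sum_y\mathsf G(y+\square)^2$, where $\mathsf G$ is the Green measure of $L$. The measure $\mathsf G$ is infinite on cubes if $d\le\alpha$, and has density proportional to $|x|^{\alpha-d}$ otherwise. The sum therefore diverges whenever $d\le2\alpha$, and Theorem \ref{cell} fails in all these dimensions.

This does not rule out homogenization at a slower rate. For weak random force fields, the non-rigorous renormalization analysis of \cite{Fog} predicts the critical dimension $2\alpha-2$. Our argument gives no information on random media with $d\le2\alpha$.
\end{example}

\appendix
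\section{Properties of the interlaced process}

\begin{proof}[Proof of Lemma \ref{moments}]
The displacement of the $\cS^\omega$-process is the sum of a drift of speed at most $\kappa_3$ and a martingale whose second moment at time $t$ is at most $Ct$. Its jumps have length less than $1$. By Doob's inequality there is $t_0>0$, independent of $(\omega,x)$, such that the displacement stays below $1$ on $[0,t_0]$ with probability at least $1/2$.

Fix $i$. Let $s_0=T_{i-1}$ and $s_{n+1}=\inf\{s>s_n:|Y_s-Y_{s_n}|\ge1\}$, and let $N_i$ be the number of $n\ge0$ with $s_n<T_i$. Condition on all the marks and on the history up to $T_{i-1}$. The time $T_i-T_{i-1}$ is still exponential. By the strong Markov property, $N_i$ is then dominated by a geometric variable with success probability $\frac12(1-e^{-\kappa_2\nu(B^c)t_0})$. Moreover,
\[
|S_i|\le2\cdot3^d|\Gamma|N_i,\qquad \ell_i:=|Z_i|+\sup_{T_{i-1}\le s<T_i}|Y_s-Y_{T_{i-1}}|\le|Z_i|+2N_i .
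\]
The index $n_j$ is a function of the marks, and it is geometric with mean at most $C2^{j\alpha}$. Minkowski's inequality, applied conditionally on the marks, gives $\E_x|\Sigma_j|^p\le C\E n_j^p\le C2^{j\alpha p}$. Similarly, $\E G_j^p\le\E\sum_{i\le n_j}(T_i-T_{i-1})^p\le C2^{j\alpha}$.

Given only the history up to $T_{i-1}$, the conditional mean of $\ell_i^\beta$ is at most $C$, and that of $1\wedge\e\ell_i$ is at most $C\rho(\e)$. The events $\{i\le n_j\}$ and $\{T_{i-1}\le t\}$ belong to this history. The functions $s^\beta$ and $1\wedge\e s$ are subadditive, so summing over $i$ gives the remaining three bounds.
\end{proof}

\begin{proof}[Proof of Lemma \ref{local}]
We argue by induction on $n$. The case $n=0$ holds because the law of the marked points does not depend on the medium. For the induction step, condition on $\mathcal G_{n-1}$, which fixes $T_{n-1},T_n,Z_n,U_n$ and $Y_{T_{n-1}}$. It suffices to compare the two conditional laws on the event $\{\cR_n=R\}$, for each finite set $R$ with $(R+\Gamma)\cup(R+\fl{Z_n}+\Gamma)\subset A$.

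By Assumption \ref{A2} and the choice of $\Gamma$, the coefficients of $\cS^\omega$ and $\cS^{\omega'}$ agree on the open set $O=R+(-1,2)^d$. Well-posedness of a martingale problem implies uniqueness for the problem stopped when the path or its left limit leaves an open set \cite[Theorem 4.6.1]{EK}. So the two processes, stopped on leaving $O$, have the same law.

The closure of $R+\square$ lies in $O$. Hence the stopped process determines the event $\{\cR_n=R\}$ and, on this event, the path on $[T_{n-1},T_n)$. On the same event $\fl{Y_{T_n-}}\in R+\{0,1\}^d$, so that $k(\omega,Y_{T_n-},Z_n)=k(\omega',Y_{T_n-},Z_n)$. The rule defining $Y_{T_n}$ is therefore the same in both media.
\end{proof}

\end{document}
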